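# Computing polylogarithmic-approximate pure Nash equilibria in network design games via global moves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Network design with fair cost sharing is a standard model of selfish network formation. Pure Nash equilibria exist in these games, but finding one is PLS-complete, even in undirected graphs. For approximate equilibria, the known polynomial-time guarantee is linear in the number $n$ of players. We give a deterministic polynomial-time algorithm that computes an $O(\log^3 n\,(\log\log n)^2)$-approximate pure Nash equilibrium in every undirected graph with arbitrary terminal pairs. With one more logarithmic factor, the network it outputs also costs at most $2+\varepsilon$ times the optimum. The algorithm extends to arbitrary economies of scale and to polynomially bounded player weights. It builds on the global moves that Caragiannis and Jiang introduced for cut games. We solve a relaxation of the problem of finding a coalition that can be rerouted much more cheaply. A non-empty solution is rounded to a simultaneous move that lowers the potential considerably. An empty solution certifies that small disturbances cannot set off a large cascade of deviations.

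## 1 Introduction

A stable network is a useful proposal to selfish users only if it can be found efficiently. We study this computational question for the network design games of Anshelevich et al. [3]. Each of $n$ players selects a path between her two terminals in a graph, and the cost of every edge is split equally among its users. A state is a pure Nash equilibrium if no player can pay less by selecting another path.

Rosenthal's potential [15] shows that equilibria exist. Computing one is PLS-complete, as Syrgkanis [16] proved for directed graphs and Bilò et al. [4] for undirected ones. This leads to $\rho$-approximate equilibria, in which no player can reduce her cost by a factor of more than $\rho$. The algorithm of Bilò et al. [4] runs in polynomial time for $\rho=\Omega(n)$. Constant factors are known in special cases, namely rings [4] and metric facility location with uniform costs [12]. To the best of our knowledge, it has been open whether a polylogarithmic factor is achievable in polynomial time in general undirected graphs. Giannakopoulos [10] also points out the lack of positive results for these games.

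Two standard approaches fall short. An approximate minimizer of the potential gives no guarantee to a player whose cost is a tiny part of the total. The scaling method of Caragiannis et al. [5] does handle costs of very different magnitudes, but it requires that equilibria have nearly optimal potential. This fails already for two parallel edges of costs $n$ and $1$. The state in which everybody uses the first edge is an exact equilibrium, and its potential is $n$ times the optimum.

**Our results and techniques.** We compute $O(\log^3 n\,(\log\log n)^2)$-approximate equilibria in undirected graphs in deterministic polynomial time. The cost of the resulting network is $O(\log n)$ times the optimum. Alternatively, we obtain an $O(\varepsilon^{-1}\log^4 n\,(\log\log n)^2)$-approximate equilibrium that costs at most $2+\varepsilon$ times the optimum. Both statements follow from one theorem, which also allows weighted players and a different concave cost function on each edge.

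The main idea comes from the work of Caragiannis and Jiang [6] on cut games. Following [5], they divide the players into blocks by magnitude and process two consecutive blocks at a time. They observe that the lighter block need not be prepared by unilateral moves alone. What the next phase needs is *low stretch*, meaning that no subset of the block gains much by moving simultaneously. They solve a semidefinite program that either certifies low stretch or can be rounded to a *global move*. For cut games, this improves a constant. For network design, we show that the same principle gives an exponential improvement.

Two new ingredients are needed. The first is a notion of stretch suited to decreasing costs. A deviating player may be helped by others who later leave, so her payment does not bound her final contribution to the potential. We therefore compare what a coalition currently pays with the potential needed to add its new paths *on top of* the current state. This quantity controls both simultaneous moves and arbitrarily long sequences of unilateral ones.

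The second ingredient is a combinatorial relaxation that replaces the semidefinite program. Each terminal receives a charge, which is small if many other terminals are nearby, in each of logarithmically many metrics. We repeatedly discard players with a large charge. If nobody survives, the order of removal certifies low stretch. Otherwise, we route the survivors cheaply through a hierarchy of hubs.

**Related work.** Much of the literature on these games concerns the cost of the best equilibrium. It is $O(\log n)$ times the optimum [3], and a recent preprint [17] improves this to $O((\log\log n)^2)$ for undirected graphs. These bounds do not come with efficient algorithms. Giannakopoulos [10] obtains an approximation scheme for equilibria under smoothed analysis, whereas our guarantees hold in the worst case.

For weighted players, Chen and Roughgarden [8] use an approximate potential to prove that $O(\log w_{\max})$-approximate equilibria exist. They also establish an existential trade-off between stability and cost. We use a variant of their potential and obtain an algorithmic trade-off, with larger factors.

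Finding a profitable coalition is a density version of non-uniform buy-at-bulk network design. Polylogarithmic approximations for that problem and related density problems are due to Chekuri et al. [7]; see [9] for recent progress. We give a direct routine with the guarantee we need, and it borrows several ideas. The removal process follows the cost-sharing mechanisms of Moulin and Shenker [13]. Cost shares defined through balls around terminals appear in Pál and Tardos [14]. Gupta et al. [11] combine local density, nets, and spanners for uniform buy-at-bulk. Our sparsification step is the greedy spanner of Althöfer et al. [2].

**Roadmap.** Section 2 defines the games and the notion of stretch. Section 3 describes the algorithm and states Theorem 3.1. Section 4 analyzes global moves, and Section 5 derives the theorem. The rounding bound is proved in Section 6, and Section 7 discusses what remains open. Proofs of the claims are in the appendix.

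## 2 Preliminaries

A *network design game* is played on a connected undirected graph $G=(V,E)$. Player $i$ has terminals $s_i,t_i$ and a positive integer weight $w_i$. We write $w(R)$ for the total weight of a set $R$ of players and $N$ for the total weight of all players. In an *unweighted* game, all weights are $1$ and $N=n$.

Each edge $e$ has a *unit cost function* $f_e:\{1,\dots,N\}\to\mathbb{Q}_{\ge0}$ such that $f_e(x)$ is non-increasing and $xf_e(x)$ is non-decreasing. Setting $f_e(x)=Nf_e(N)/x$ for $x>N$ preserves both properties. Let $c_e=f_e(1)$. *Fair cost sharing* is the case $f_e(x)=c_e/x$.

A *state* $S=(P_1,\dots,P_n)$ consists of a simple $s_i$–$t_i$ path for each player. The *load* $x_e$ is the total weight of the players using $e$. Player $i$ pays
$$\mathrm{cost}_i(S)=w_i\sum_{e\in P_i}f_e(x_e).$$
Let $\mathrm{cost}_R(S)=\sum_{i\in R}\mathrm{cost}_i(S)$. The *social cost* $\mathrm{SC}(S)$ is the sum of the costs of all players. A *$\rho$-move* is a unilateral change of path that takes a player's cost from $a$ to less than $a/\rho$. A state with no $\rho$-move is a *$\rho$-approximate pure Nash equilibrium*. A best response can be found by a shortest-path computation.

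Let $c(P)=\sum_{e\in P}c_e$, and let $b_i$ be the minimum of $c(P)$ over all $s_i$–$t_i$ paths. Since $c_e/N\le f_e(x)\le c_e$ for $1\le x\le N$, every state satisfies
$$w_i\,c(P_i)/N\le \mathrm{cost}_i(S)\le w_i\,c(P_i).\tag{1}$$

We use the potential
$$\Phi(S)=\sum_{e}F_e(x_e),\qquad F_e(x)=\sum_{z=1}^{x}f_e(z).$$
Let $H_r$ be the $r$-th harmonic number, and put $H=H_N$ and $h=H_{w_{\max}}$, where $w_{\max}=\max_i w_i$. In unweighted games, $h=1$.

**Claim 2.1.** *For integers $1\le r\le x$, we have $rf_e(x)\le F_e(x)-F_e(x-r)\le H_r\,rf_e(x)$. In particular, $\Phi(S)\le H\cdot\mathrm{SC}(S)$.*

**Claim 2.2.** *If a player changes her path and her cost goes from $a$ to $a'$, then $\Phi$ decreases by at least $a-ha'$ and the social cost increases by at most $a'$.*

A *routing* $T$ of a set $R$ of players assigns a simple $s_i$–$t_i$ path $T_i$ to each $i\in R$. Let $y_e$ be the total weight that $T$ places on $e$. Given a state $S$ with loads $x_e$, define
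$$g_e(y)=F_e(x_e+y)-F_e(x_e),\qquad A_S(T)=\sum_e g_e(y_e).$$
We call $A_S(T)$ the *surcharge* of $T$. It is the increase in potential if the paths of $T$ are added and nothing is removed. Each $g_e$ is non-decreasing and concave with $g_e(0)=0$. Hence, it is subadditive, and $g_e(y)/y$ is non-increasing. We write $(S_{-R},T)$ for the state in which $R$ has switched to $T$.

**Claim 2.3.** *For every state $S$ and every routing $T$ of a set $R$,*
$$\Phi(S_{-R},T)\le\Phi(S)-\mathrm{cost}_R(S)+2A_S(T),\qquad \mathrm{SC}(S_{-R},T)\le \mathrm{SC}(S)+A_S(T).$$

We say that $S$ has *stretch at most $\sigma$* for a set $B$ of players if $\mathrm{cost}_R(S)\le\sigma A_S(T)$ for every $R\subseteq B$ and every routing $T$ of $R$.

## 3 The algorithm

The algorithm receives a game, an initial state $S_{\rm in}$, and an integer $\beta\ge1$ that trades stability for social cost. Let $L=2^\kappa$ be the smallest power of two with
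$$2^L>4NL^2.\tag{2}$$
Then $\kappa\ge4$, $L=O(\log N)$, and $2^L$ is polynomial in $N$. The remaining parameters are
$$\Lambda=672\beta\kappa L^2,\quad \sigma=32\kappa\Lambda,\quad \rho=4hH\sigma,\quad \Theta=2\rho^3|E|N^4,\quad \Delta=3|E|N\Theta.$$

Put $U_k=\Delta^{1-k}\max_i b_i$. Block $B_k$ consists of the players with $U_{k+1}<b_i\le U_k$. Let $m$ be the index of the last non-empty block, or $0$ if there is none. Note that $B_0=B_{m+1}=\emptyset$.

A state is *tame* if $c(P_i)\le\rho Nb_i$ for every player $i$. The routine TRIM() moves each player who violates this condition, one at a time, to a path with $c(P)=b_i$. By (1), each such change is a $\rho$-move. Players with $b_i=0$ belong to no block and pay nothing in a tame state.

> **Algorithm 1: computing an approximate equilibrium**
>
> 1. $S\leftarrow\mathrm{TRIM}(S_{\rm in})$.
> 2. For phase $k=0,1,\dots,m$, repeat:
>    - *Local step.* If a player in $B_k$ has a $\rho$-move, let her play a best response.
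>    - *Global step.* Otherwise, if $\mathrm{GLOBAL}(S,B_{k+1})$ returns a pair $(X,T)$, set $S\leftarrow\mathrm{TRIM}(S_{-X},T)$.
>    - Otherwise, end the phase.
> 3. Return $S_{\rm out}=S$.

By (1), a best response $P$ of player $i$ satisfies $c(P)\le Nb_i$. So the state is tame between steps, and the call to TRIM() in a global step affects only players of $X$.

We now describe $\mathrm{GLOBAL}(S,B)$. The functions $g_e$ refer to the input state $S$. For each *level* $j\in\{0,\dots,L-1\}$, give edge $e$ the length
$$\ell_j(e)=g_e(2^j)/2^j,$$
and let $d_j$ be the resulting shortest-path distance. This is the surcharge per unit of weight when $2^j$ units travel together. By concavity, $d_0\ge d_1\ge\dots\ge d_{L-1}$.

The players of $B$ are divided into *classes*. For an integer $q$, class $q$ contains those with $2^q\le\mathrm{cost}_i(S)/w_i<2^{q+1}$, and its *radius* is $\lambda=2^q/\Lambda$. A player $i$ of this class is *open* at level $j$ if $d_j(s_i,t_i)>\lambda$. The levels at which she is open form an initial segment.

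We treat all terminals as distinct objects, even when they lie at the same node. A terminal $v$ has the weight $w_v$ of its owner. For a subset $X$ of a class, let $Y_j$ be the set of terminals of those players in $X$ who are open at level $j$. For $v\in Y_j$, let $\mu_j(v)$ be the total weight of the terminals $u\in Y_j$ with $d_j(u,v)\le\lambda$, including $v$ itself. The *charge* of a terminal $v$ of $X$ is
$$\pi_X(v)=\sum_{j:\,v\in Y_j}\frac{2^j}{\mu_j(v)}.$$
We call $X$ a *core* if all its terminals have charge at most $L^2$. Finding a non-empty core is our relaxation of finding a profitable coalition.

> **Algorithm 2: the routine GLOBAL$(S,B)$**
>
> 1. For each non-empty class of $B$:
>    - Let $X$ be the whole class.
>    - While some terminal $v$ has $\pi_X(v)>L^2$, remove its owner from $X$.
>    - If $X\ne\emptyset$, return $(X,\mathrm{ROUND}(X))$.
> 2. Return "none".

The routine ROUND() turns a core $X$ of radius $\lambda$ into a routing. No player of $X$ is open at level $L-1$, because her terminals would have charge at least $2^{L-1}/(2N)>L^2$. Let $j(i)$ be the first level at which player $i$ is not open. The routine has three stages.

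*Hubs.* Let $Z_0$ be the set of all terminals of $X$, and put $p_0(v)=v$. For each level $j$, call $v\in Y_j$ a *peak* if at least one of the following holds:

- $\mu_j(v)\ge2^j/L$;
- $\mu_j(u)\le2\mu_j(v)$ for every $u\in Y_j$ with $d_j(u,v)\le\lambda$.

Let $Z_{j+1}$ be a maximal set of peaks whose pairwise $d_j$-distances exceed $2\lambda$. For $v\in Y_j$, let $p_{j+1}(v)$ be a member of $Z_{j+1}$ nearest to $v$ under $d_j$.

*Links.* The *itinerary* of player $i$ is
$$p_0(s_i),\,p_1(s_i),\dots,p_{j(i)}(s_i),\,p_{j(i)}(t_i),\dots,p_1(t_i),\,p_0(t_i).$$
Consecutive entries form a *link*. The link $\{p_j(v),p_{j+1}(v)\}$ has level $j$, and the middle link has level $j(i)$. For each level, scan its links in any order. Keep a link unless its ends are already joined by a path of at most $2L$ kept links of that level.

*Paths.* Represent each kept link of level $j$ by a fixed $d_j$-shortest path in $G$. Replace each link of an itinerary by at most $2L$ kept links of the same level, and replace these by their paths. This gives an $s_i$–$t_i$ walk, from which we extract a simple path $T_i$.

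Our main result is the following.

**Theorem 3.1.** *Algorithm 1 is deterministic and runs in time polynomial in the input length, $N$, and $\beta$. It returns a $2\rho$-approximate pure Nash equilibrium, where*
$$\rho=O\big(\beta h\log^3N\,(\log\log N)^2\big).$$
*Furthermore, $\mathrm{SC}(S_{\rm out})\le(1+H/\beta)\,\mathrm{SC}(S_{\rm in})$. In particular, an $O(\log^3n\,(\log\log n)^2)$-approximate pure Nash equilibrium of an unweighted game can be computed in polynomial time.*

## 4 Properties of global moves

We treat the two possible outcomes of GLOBAL() in turn, starting with the certificate.

**Lemma 4.1.** *If $\mathrm{GLOBAL}(S,B)$ returns "none", then $S$ has stretch at most $\sigma$ for $B$.*

*Proof.* Fix a non-empty $R\subseteq B$ and a routing $T$ of $R$. Let $R'$ consist of the players $i\in R$ with $\mathrm{cost}_i(S)/w_i\ge\mathrm{cost}_R(S)/(2N)$. Then $\mathrm{cost}_{R'}(S)\ge\mathrm{cost}_R(S)/2$, and $R'$ meets at most $\log_2(2N)+2\le L$ classes. Denoting by $\lambda_i$ the radius of the class of $i$, we have
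$$\mathrm{cost}_R(S)\le4\Lambda\sum_{i\in R'}w_i\lambda_i.\tag{3}$$

Every player $i\in R'$ was removed because of some terminal $v_i$. For each level $j$ at which she is open, let $\mu_{ij}$ be the value of $\mu_j(v_i)$ just before her removal. With $\tau_j=2^j/L^2$, the removal condition implies
$$\sum_{j:\ i\text{ open at }j}\min\{1,\tau_j/\mu_{ij}\}\ge1.$$
The terms smaller than $1/(2L)$ contribute at most $1/2$. Dropping them and scaling down the others, we obtain numbers $\alpha_{ij}\ge0$ with $\sum_j\alpha_{ij}=1/2$. Whenever $\alpha_{ij}>0$, player $i$ is open at level $j$ and
$$\alpha_{ij}\le\min\{1,\tau_j/\mu_{ij}\},\qquad\mu_{ij}\le2L\tau_j.\tag{4}$$

View each edge $e$ as a unit interval over which each length $\ell_j(e)$ is spread uniformly. If $\alpha_{ij}>0$, then $T_i$ has $\ell_j$-length greater than $\lambda_i$. Let the pair $(i,j)$ *mark* a segment of $T_i$ that starts at $v_i$ and has $\ell_j$-length exactly $\lambda_i/2$. For a point $z$ of edge $e$, put
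$$\psi_e(z)=\sum_{(i,j)\text{ marks }z}w_i\,\alpha_{ij}\,\ell_j(e).$$
Integrating over the graph gives
$$\sum_e\int_0^1\psi_e(z)\,dz=\frac14\sum_{i\in R'}w_i\lambda_i.\tag{5}$$

We show that $\psi_e(z)\le2\kappa\,g_e(y_e)$ at every interior point $z$ of $e$. This is trivial if $y_e=0$, so assume $y_e\ge1$.

First, consider the levels with $2^j\ge y_e$. For these, $\ell_j(e)\le g_e(y_e)/y_e$. The players who mark $z$ use $e$ in $T$, so their total weight is at most $y_e$. These levels therefore contribute at most $g_e(y_e)/2$ altogether.

Next, fix a level $j$ with $2^j<y_e$ and a class of radius $\lambda$. Let $i_1,\dots,i_p$ be the players of this class who mark $z$ at level $j$, listed in *reverse* order of removal. Let $W_t=w_{i_1}+\dots+w_{i_t}$. Each terminal $v_{i_t}$ is joined to $z$ by a segment of $\ell_j$-length at most $\lambda/2$. As the graph is undirected, these terminals are pairwise within $d_j$-distance $\lambda$.

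Just before $i_t$ was removed, all of $i_1,\dots,i_t$ were present and open at level $j$. Hence, $\mu_{i_tj}\ge W_t$. By (4), we get $W_p\le2L\tau_j$ and
$$\sum_{t=1}^p w_{i_t}\alpha_{i_tj}\le\sum_{t=1}^p w_{i_t}\min\Big\{1,\frac{\tau_j}{W_t}\Big\}\le\int_0^{2L\tau_j}\min\Big\{1,\frac{\tau_j}{u}\Big\}\,du=\tau_j\big(1+\ln(2L)\big).$$
Since $\kappa\ge4$, we have $1+\ln(2L)\le\kappa+1$. Also, $\tau_j\ell_j(e)=g_e(2^j)/L^2\le g_e(y_e)/L^2$. So this class and level contribute at most $(\kappa+1)g_e(y_e)/L^2$. There are at most $L^2$ choices of a class and a level, and therefore
$$\psi_e(z)\le(\kappa+3/2)\,g_e(y_e)\le2\kappa\,g_e(y_e).$$

Now (5) gives $\sum_{i\in R'}w_i\lambda_i\le8\kappa A_S(T)$. By (3), $\mathrm{cost}_R(S)\le32\kappa\Lambda A_S(T)=\sigma A_S(T)$. ∎

For the other outcome, we need a bound on the surcharge of the rounded solution. It is proved in Section 6.

**Lemma 4.2.** *If $X$ is a core of radius $\lambda$, then $T=\mathrm{ROUND}(X)$ satisfies $A_S(T)\le168\,\kappa L^2\lambda\,w(X)$.*

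**Lemma 4.3.** *Suppose that $\mathrm{GLOBAL}(S,B_{k+1})$ returns $(X,T)$, and let $\delta=\Phi(S)-\Phi(S_{-X},T)$. Then $\delta\ge U_{k+2}/(2N)$ and $\mathrm{SC}(S_{-X},T)\le\mathrm{SC}(S)+\delta/\beta$.*

*Proof.* Let $X$ lie in class $q$. Lemma 4.2 and the choice of $\Lambda$ give
$$A_S(T)\le\frac{2^qw(X)}{4\beta}\le\frac{\mathrm{cost}_X(S)}{4\beta}.$$
By Claim 2.3, $\delta\ge\mathrm{cost}_X(S)/2$, and the social cost increases by at most $A_S(T)\le\delta/\beta$. Since $X$ contains a player of $B_{k+1}$, inequality (1) gives $\mathrm{cost}_X(S)\ge U_{k+2}/N$. ∎

## 5 Proof of Theorem 3.1

Since $\rho\ge2h$, Claim 2.2 shows that a $\rho$-move by a player of cost $a$ lowers the potential by at least $a/2$. Together with Lemma 4.3, this means that the potential never increases.

Fix a phase $k$ and any finite initial sequence of its steps, leading from state $S$ to state $S'$. We use the following notation:

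- $D=\Phi(S)-\Phi(S')$ is the drop in potential.
- $R\subseteq B_k$ is the set of players who make a local step, and $T$ consists of their paths in $S'$.
- $M$ is the sum, over all local steps, of the moving player's cost just before the step.

By the previous paragraph,
$$M\le2D.\tag{6}$$

Call an edge *cheap* if $c_e\le\rho NU_{k+1}$. In a tame state, the players of $B_{k+1}$ use only cheap edges. Put
$$\Gamma=\rho|E|N^2U_{k+1},$$
so that $\sum_{e\text{ cheap}}Nc_e\le\Gamma$. The first claim bounds the potential that the players of $R$ can release.

**Claim 5.1.** $D\le\Gamma+H\cdot\mathrm{cost}_R(S)$.

The second says that their payments along the way cover the surcharge of their final paths.

**Claim 5.2.** $A_S(T)\le\Gamma+hM/\rho$.

The certificate from the previous phase connects the two claims.

**Lemma 5.3.** *We have $D\le\rho\Gamma$. Every edge whose load differs between $S$ and $S'$ has $c_e\le\Theta U_{k+1}$.*

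*Proof.* If $k\ge1$, phase $k-1$ ended when $\mathrm{GLOBAL}(S,B_k)$ returned "none". Thus, $\mathrm{cost}_R(S)\le\sigma A_S(T)$ by Lemma 4.1. This also holds for $k=0$, where $R$ is empty. Claims 5.1 and 5.2, inequality (6), and $\rho=4hH\sigma$ give
$$D\le\Gamma+H\sigma\Big(\Gamma+\frac{2hD}{\rho}\Big)=(1+H\sigma)\Gamma+\frac D2.$$
Hence, $D\le2(1+H\sigma)\Gamma\le\rho\Gamma$.

By (1) and (6), every $i\in R$ has $b_i\le NM\le2\rho N\Gamma$. By tameness, every edge she uses in $S$ or $S'$ has $c_e\le2\rho^2N^2\Gamma=\Theta U_{k+1}$. All other players who changed paths belong to $B_{k+1}$ and use cheap edges in both states. ∎

We can now show that later phases disturb a block only slightly.

**Lemma 5.4.** *If the algorithm terminates, $S_{\rm out}$ is a $2\rho$-approximate pure Nash equilibrium.*

*Proof.* Players outside the blocks pay nothing. Let $i\in B_k$, and let $S^k$ be the state at the end of phase $k$. Player $i$ has no $\rho$-move in $S^k$, and her path never changes afterwards. By Lemma 5.3, the loads in $S^k$ and $S_{\rm out}$ differ only on edges with $c_e\le\Theta U_{k+2}$. So, for every $s_i$–$t_i$ path $P$,
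$$\big|\mathrm{cost}_i((S_{\rm out})_{-i},P)-\mathrm{cost}_i(S^k_{-i},P)\big|\le w_i|E|\Theta U_{k+2}=\frac{w_iU_{k+1}}{3N}\le\frac13\,\mathrm{cost}_i(S^k_{-i},P).$$
The last inequality uses (1) and $c(P)\ge b_i>U_{k+1}$. Applying this to her own path and to an arbitrary alternative $P$, we obtain
$$\mathrm{cost}_i(S_{\rm out})\le\frac43\,\mathrm{cost}_i(S^k)\le\frac{4\rho}3\,\mathrm{cost}_i(S^k_{-i},P)\le2\rho\,\mathrm{cost}_i((S_{\rm out})_{-i},P).\qquad∎$$

**Lemma 5.5.** *The algorithm terminates in time polynomial in the input length, $N$, and $\beta$.*

*Proof.* A global step in phase $k$ lowers the potential by at least $U_{k+2}/(2N)$, by Lemma 4.3. A local step lowers it by at least $U_{k+1}/(2N)$, by (1). Lemma 5.3 applies to every finite initial sequence of steps, so the phase has at most
$$\frac{2N\rho\Gamma}{U_{k+2}}=2\rho^2|E|N^3\Delta$$
steps. The number of phases is polynomial, because the ratio of any two positive values $b_i$ is at most exponential in a polynomial of the input length.

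Each step consists of polynomially many shortest-path computations, charge evaluations, and greedy selections. These involve only values $f_e(x)$ with $x\le N+2^{L-1}$, and all numbers have polynomial bit length. ∎

It remains to bound the social cost. A $\rho$-move by a player of cost $a$, whether in a local step or in TRIM(), raises the social cost by at most $a/\rho$ and lowers the potential by at least $a/2$. As $\rho\ge2\beta$, the increase in social cost is at most $1/\beta$ times the drop in potential. Lemma 4.3 gives the same bound for simultaneous moves. Summing over the execution and using Claim 2.1,
$$\mathrm{SC}(S_{\rm out})\le\mathrm{SC}(S_{\rm in})+\Phi(S_{\rm in})/\beta\le(1+H/\beta)\,\mathrm{SC}(S_{\rm in}).$$
Finally, $\rho=O(\beta hH\kappa^2L^2)$, which is the bound stated in Theorem 3.1. ∎

## 6 Properties of rounding

Here we prove Lemma 4.2. We first show that the hubs are close to the terminals and few in number. We then bound the surcharge of the paths between them.

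### 6.1 The hubs

Fix a level $j$ and a terminal $v\in Y_j$. Since $X$ is a core, $\mu_j(v)\ge2^j/L^2$. If $v$ is not a peak, some terminal of $Y_j$ within $d_j$-distance $\lambda$ has more than twice its value of $\mu_j$. Move to that terminal and repeat. After $\kappa$ such moves, the value would be at least $2^j/L$, so we reach a peak within $\kappa$ moves. By the maximality of $Z_{j+1}$, this peak is within distance $2\lambda$ of a member of $Z_{j+1}$. Thus, $p_{j+1}(v)$ exists and
$$d_j(v,p_{j+1}(v))\le(\kappa+2)\lambda.$$
Distances do not increase with the level, so also $d_j(v,p_j(v))\le(\kappa+2)\lambda$ whenever $p_j(v)$ is defined. Recall that $d_{j(i)}(s_i,t_i)\le\lambda$. By the triangle inequality, the ends of every link of level $j$ are at $d_j$-distance at most
$$(2\kappa+5)\lambda\le4\kappa\lambda.\tag{7}$$

To count the hubs, for $z\in Z_{j+1}$ let $Q_z$ be the set of terminals of $Y_j$ within $d_j$-distance $\lambda$ of $z$. These sets are disjoint, and $Q_z$ has weight $\mu_j(z)$. Moreover,
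$$\sum_{u\in Q_z}w_u\Big(L+\frac{2\cdot2^j}{\mu_j(u)}\Big)\ge2^j.$$
Indeed, the first term in the parentheses suffices if $z$ satisfies the first condition for a peak, and the second suffices if it satisfies the second. Summing over all hubs and levels, and using the bound on charges in a core, we get
$$\sum_{j=0}^{L-1}2^j|Z_{j+1}|\le\sum_{u\in Z_0}w_u\big(L^2+2\pi_X(u)\big)\le6L^2w(X).$$
The links of level $j$ have their ends in $Z_j\cup Z_{j+1}$. Writing $\nu_j=|Z_j\cup Z_{j+1}|$ and using $|Z_0|\le2w(X)$, we conclude that
$$\sum_{j=0}^{L-1}2^j\nu_j\le|Z_0|+3\sum_{j=0}^{L-1}2^j|Z_{j+1}|\le19L^2w(X).\tag{8}$$

### 6.2 The paths

The kept links of level $j$ form a graph with no cycle of length at most $2L+1$. This graph has at most $2\nu_j$ edges. Otherwise, repeatedly deleting vertices of degree at most two would leave a non-empty subgraph of minimum degree at least three. A breadth-first search of depth $L$ in that subgraph would reach at least $2^L$ distinct terminals. By (2), this exceeds the number of terminals, which is at most $2N$.

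Let $E_j$ be the union of the paths representing the kept links of level $j$. By (7),
$$\sum_{e\in E_j}\ell_j(e)\le8\kappa\lambda\,\nu_j.\tag{9}$$

Let $y_{ej}$ be the weight that traverses $e$ in the level-$j$ parts of the players' walks, counted with multiplicity. It is zero outside $E_j$. An itinerary has at most two links of each level, and each is replaced by at most $2L$ kept links. By (7) again,
$$\sum_e y_{ej}\,\ell_j(e)\le16\kappa L\lambda\,w(X).\tag{10}$$

For every integer $y\ge0$, we have $g_e(y)\le(2^j+y)\ell_j(e)$. This follows from monotonicity if $y\le2^j$ and from concavity otherwise. The load of $T$ on $e$ is at most $\sum_jy_{ej}$. Subadditivity and (8)–(10) now give
$$A_S(T)\le\sum_{j=0}^{L-1}\sum_{e\in E_j}(2^j+y_{ej})\,\ell_j(e)\le8\kappa\lambda\cdot19L^2w(X)+16\kappa L^2\lambda\,w(X)=168\,\kappa L^2\lambda\,w(X).$$
This proves Lemma 4.2. ∎

## 7 Extensions and open problems

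Theorem 3.1 allows any initial state, so it can be combined with an approximation algorithm for the social cost. Under fair cost sharing, the optimal social cost $\mathrm{OPT}$ is the cost of a minimum Steiner forest for the terminal pairs. A Steiner forest of cost at most $2\,\mathrm{OPT}$ can be found in polynomial time [1]. Starting from it, with $\beta=1$ or $\beta=\lceil2H/\varepsilon\rceil$, gives the following.

**Corollary 7.1.** *Consider an unweighted undirected network design game with fair cost sharing, and let $\varepsilon\in(0,1]$. Each of the following can be computed deterministically in time polynomial in the input length and $1/\varepsilon$:*

1. *an $O(\log^3n\,(\log\log n)^2)$-approximate pure Nash equilibrium of cost $O(\log n)\cdot\mathrm{OPT}$;*
2. *an $O(\varepsilon^{-1}\log^4n\,(\log\log n)^2)$-approximate pure Nash equilibrium of cost at most $(2+\varepsilon)\,\mathrm{OPT}$.*

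We have proved no lower bound, and it remains open whether a constant factor is achievable for unweighted players. Directed graphs are also open. The argument of Section 5 uses undirectedness only through Lemmas 4.1 and 4.3, so any directed routine with those two guarantees would give an $O(\sigma\log n)$-approximate equilibrium in unweighted games. Finally, we do not know how to handle players with more than two terminals, or how to make the running time polynomial in $\log N$ when the weights are large.

## References

[1] A. Agrawal, P. Klein, and R. Ravi. When trees collide: An approximation algorithm for the generalized Steiner problem on networks. *SIAM Journal on Computing*, 1995.

[2] I. Althöfer, G. Das, D. Dobkin, D. Joseph, and J. Soares. On sparse spanners of weighted graphs. *Discrete & Computational Geometry*, 1993.

[3] E. Anshelevich, A. Dasgupta, J. Kleinberg, É. Tardos, T. Wexler, and T. Roughgarden. The price of stability for network design with fair cost allocation. *SIAM Journal on Computing*, 2008.

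[4] V. Bilò, M. Flammini, G. Monaco, and L. Moscardelli. Computing approximate Nash equilibria in network congestion games with polynomially decreasing cost functions. *Distributed Computing*, 2021. (We quote the guarantees of this journal version.)

[5] I. Caragiannis, A. Fanelli, N. Gravin, and A. Skopalik. Efficient computation of approximate pure Nash equilibria in congestion games. *FOCS*, 2011.

[6] I. Caragiannis and Z. Jiang. Computing better approximate pure Nash equilibria in cut games via semidefinite programming. arXiv:2211.04117, 2022.

[7] C. Chekuri, M. Hajiaghayi, G. Kortsarz, and M. Salavatipour. Approximation algorithms for nonuniform buy-at-bulk network design. *SIAM Journal on Computing*, 2010.

[8] H.-L. Chen and T. Roughgarden. Network design with weighted players. *Theory of Computing Systems*, 2009.

[9] I. Gholami and M. Hajiaghayi. Nonuniform buy-at-bulk network design: Tight approximation and LP integrality gap. arXiv:2611.06894, 2026.

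[10] Y. Giannakopoulos. A smoothed FPTAS for equilibria in congestion games. arXiv:2306.10600, 2023.

[11] A. Gupta, R. Ravi, K. Talwar, and S. W. Umboh. LAST but not least: Online spanners for buy-at-bulk. arXiv:1611.00052, 2016.

[12] T. D. Hansen and O. Telelis. Improved bounds for facility location games with fair cost allocation. *COCOA*, 2009.

[13] H. Moulin and S. Shenker. Strategyproof sharing of submodular costs: Budget balance versus efficiency. *Economic Theory*, 2001.

[14] M. Pál and É. Tardos. Group strategyproof mechanisms via primal-dual algorithms. *FOCS*, 2003.

[15] R. W. Rosenthal. A class of games possessing pure-strategy Nash equilibria. *International Journal of Game Theory*, 1973.

[16] V. Syrgkanis. The complexity of equilibria in cost sharing games. *WINE*, 2010.

[17] Random group rerouting in network-design games. arXiv:2612.09624, 2026.

## A Omitted proofs

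**Proof of Claim 2.1.** The difference equals $\sum_{t=1}^rf_e(x-r+t)$. The two monotonicity assumptions give
$$f_e(x)\le f_e(x-r+t)\le\frac{x}{x-r+t}\,f_e(x)\le\frac rt\,f_e(x),$$
where the last inequality follows from $(r-t)(x-r)\ge0$. Summing over $t$ proves the first statement. For the second, take $r=x=x_e$ on each used edge. ∎

**Proof of Claim 2.2.** First remove the player, say $i$. By Claim 2.1, the potential drops by at least $a$. The social cost does not increase, since $xf_e(x)$ is non-decreasing.

Then insert her on the new path. By Claim 2.1, the potential rises by at most $ha'$. On an edge of this path with final load $x$, the social cost rises by at most $w_if_e(x)$, since the other users pay no more than before. These amounts sum to $a'$. ∎

**Proof of Claim 2.3.** Fix an edge and omit its index. Let $x$ be its load in $S$, let $r\le x$ be the part due to $R$, and let $y$ be its load in $T$. If $x=0$, its potential changes by exactly $g(y)$.

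Otherwise, define $\tilde f(z)=f(\max\{z,x\})$ and $\tilde F(z)=\sum_{t=1}^z\tilde f(t)$. Since $\tilde f\le f$, with equality from $x$ onwards, we have $F(z)-F(x)\le\tilde F(z)-\tilde F(x)$ for every $z\ge0$. As $\tilde f$ is non-increasing,
$$F(x-r+y)-F(x)\le-rf(x)+\sum_{t=1}^y\tilde f(x-r+t)\le-rf(x)+\sum_{t=1}^yf(\max\{t,x\}).$$
Since $\max\{t,x\}\le x+t\le2\max\{t,x\}$ and $zf(z)$ is non-decreasing, $f(\max\{t,x\})\le2f(x+t)$. The right-hand side is therefore at most $-rf(x)+2g(y)$. Summing over the edges proves the first inequality.

For the second, the new load is at most $x+y$. So the social cost of the edge does not rise if $y=0$, and otherwise rises by at most $yf(x+y)\le g(y)$. ∎

**Proof of Claim 5.1.** A cheap edge contributes at most $F_e(x_e)\le Nc_e$ to $D$, so the cheap edges contribute at most $\Gamma$ in total.

Let $e$ be any other edge, and let $r_e$ be the weight of the players of $R$ who use it in $S$. No player of $B_{k+1}$ uses $e$ in $S$, so its load in $S'$ is at least $x_e-r_e$. If $r_e=0$, its contribution is non-positive. Otherwise, Claim 2.1 bounds the contribution by $Hr_ef_e(x_e)$. These terms sum to at most $H\cdot\mathrm{cost}_R(S)$. ∎

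**Proof of Claim 5.2.** A cheap edge contributes $g_e(y_e)\le Nc_e$ to $A_S(T)$, so the cheap edges contribute at most $\Gamma$ in total.

Fix any other edge $e$. List chronologically the local steps in which the newly chosen path contains $e$. A player may appear several times. Let $\omega_1,\dots,\omega_p$ be the weights of the moving players, and put $z_t=\omega_1+\dots+\omega_t$, with $z_0=0$. Every path of $T$ was chosen in a local step, so $y_e\le z_p$.

Just after the $t$-th listed step, no player of $B_{k+1}$ uses $e$. Every user of $e$ either has not moved in this phase or chose her current path in one of the first $t$ listed steps. The load is thus at most $x_e+z_t$. By Claim 2.1, the moving player then pays on $e$ at least
$$\omega_tf_e(x_e+z_t)\ge\frac{g_e(z_t)-g_e(z_{t-1})}{h}.$$
These payments sum to at least $g_e(z_p)/h\ge g_e(y_e)/h$.

Every local step is a $\rho$-move, so the costs of the moving players just after their steps sum to at most $M/\rho$. Hence, the edges that are not cheap contribute at most $hM/\rho$ to $A_S(T)$. ∎
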